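\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\PP{\mathbb P}
\def\O{\mathcal O}\def\cH{\mathcal H}\def\Cc{\mathfrak C}\def\one{\mathbf 1}
\def\FS{\mathrm{Lag_{vc}}}\def\HH{\mathrm{HH}}\def\tM{\widetilde M}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}
\def\qgr{\operatorname{qgr}}\def\Pic{\operatorname{Pic}}

\title{Mirror symmetry for elliptic noncommutative projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Kontsevich's Homological Mirror Symmetry (HMS) conjecture identifies the derived category of a Fano manifold with the derived category $D(\FS)$ of Lagrangian vanishing cycles of a Landau--Ginzburg model. For $\PP^{n-1}$ this model is
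$$X=\{x_0x_1\cdots x_{n-1}=1\}\subset(\C^*)^n,\qquad W=x_0+\dots+x_{n-1},$$
and the conjecture is known \cite{Ab,FU}.

Auroux, Katzarkov and Orlov \cite{AKO1} discovered that the equivalence survives noncommutative deformation. They proposed two mechanisms:
\begin{itemize}
\item toric noncommutative deformations come from the complexified K\"ahler class of the mirror;
\item the remaining ones appear after the mirror is partially compactified.
\end{itemize}
They established this picture for $\PP^2$, and then for Del Pezzo surfaces \cite{AKO2}, by closing up the fibers of $W$ to elliptic curves. To our knowledge, no Landau--Ginzburg mirror has been identified for a non-toric noncommutative projective space of dimension three or more. Closing up the fibers of $W$ is no longer the right operation. For $\PP^3$ it corresponds to choosing a smooth quartic surface, and no nonzero Poisson structure is tangent to such a surface.

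The principal examples of these spaces are defined by the elliptic algebras $Q_{n,k}(E,\tau)$ of Feigin and Odesskii \cite{OF}. They depend on coprime integers $0<k<n$, an elliptic curve $E$ and a point $\tau\in E$. The algebra $Q_{4,1}$ is the four-dimensional Sklyanin algebra. In this paper we construct their mirrors and prove HMS, for every pair $(n,k)$. Since $Q_{n,n-1}$ is commutative and $n=3$ is covered by \cite{AKO1,AKO2}, we assume $n\ge4$ and $k<n-1$.

Let $\Lambda$ be the Novikov field over $\C$ with variable $T$, let $\Lambda_0$ be its valuation ring, and let $\Lambda_+$ be the maximal ideal. For $0\ne\kappa\in\Lambda_+$ and $v\in\Lambda_0^*$, we write $Q(\kappa,v)$ for the algebra $Q_{n,k}$ of the Tate curve $E=\Lambda^*/\kappa^{n\Z}$ and the point $\tau=v$.

\begin{theo}\label{main}
There is a smooth Calabi--Yau variety $\bar X=\bar X_{n,k}$, containing $X$ as a dense open subset, to which $W$ extends without new critical points. The extension factors through a proper map to an affine variety, whose general fiber is the Jacobian of a curve of genus $\frac12(n-\gcd(n,k+1))$. There are an ample divisor $A$, a class $B\in H^2(\bar X,\Q)$ and a finite set $S\subset\C^*$ with the following properties.

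{\rm(a)} Give $\bar X$ an adapted K\"ahler form (\S\ref{ss:def}) in the class $c[A]$, $c>0$, and the B-field $b[A]+\hbar B$, where $b,\hbar\in\Lambda_0$ and the residue of $e^\hbar$ is not in $S$. Then
$$D(\FS(\bar X,W))\simeq \mathbf D^b(\qgr Q(\kappa,v))$$
for some $0\neq\kappa\in\Lambda_+$ and $v\equiv e^\hbar \bmod\Lambda_+$.

{\rm(b)} Every pair $(\kappa,v)$ for which the residue of $v$ is not in $S$ arises in this way.
\end{theo}

Thus $W$ is a Hamiltonian of an integrable system on $X$, and what gets compactified are the invariant tori of that system. Different values of $k$ give different integrable systems with the same Hamiltonian. For $k=n-2$ one obtains the periodic Volterra lattice.

The theorem has two limitations. It concerns the Novikov field, and we do not prove convergence over $\C$. Also, we determine the change of parameters $(c,b,\hbar)\mapsto(\kappa,v)$ only to leading order.

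We draw on several earlier works. Proving HMS by deformation from an exact situation, and removing unwanted directions by a finite symmetry, is the method of Seidel \cite{Se2} and Sheridan \cite{Sh2}. Our counts of discs without B-field come from \cite{Sh1,NU,SS}. The toric degenerations of the elliptic brackets and algebras, and their deformation weights, were studied for $\gcd(n,k+1)=1$ by Matviichuk \cite{Ma} and by Matviichuk, Pym and Schedler \cite{MPS}; \S\ref{ss:deform} adapts their calculations. The integrable systems come from the dimer model on a hexagonal lattice \cite{KO,GK}, which is related to moduli of sheaves in \cite{GI}. Cho, Hong and Lau \cite{CHL} obtained Sklyanin algebras from Fukaya categories of elliptic orbifolds, and we use their observation that the disc potential is central.

The paper is organized as follows. Chapter 2 characterizes the elliptic algebras among the deformations of their toric limit. Chapter 3 sets up the categories of vanishing cycles and studies the effect of adding one divisor to $X$. Chapter 4 constructs $\bar X$ and proves Theorem \ref{main}. Chapter 5 contains examples and questions.

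\section{Elliptic noncommutative projective spaces}

\subsection{The algebras}
Indices lie in $\Z/n$, and $[r]\in\{0,\dots,n-1\}$ represents $r$. Put
$$k'=k^{-1}\in\Z/n,\qquad s=k+1,\qquad d=\gcd(n,s),\qquad h=n/d\ge2 .$$
A {\it coset} is an orbit of $l\mapsto l+s$, that is, a residue class modulo $d$. Let $e_l$ be the basis of $\Z^n$ and $\one=\sum e_l$. Define vectors $\nu_i$ and a matrix $\lambda$ with zero diagonal by
$$\nu_i=e_{i+1}+e_{i+k}-e_i-e_{i+s},\qquad \lambda_{ij}=[j-i]+[k'(j-i)]-n\quad(i\ne j).$$

\begin{lemma}\label{l:lin}
The $\nu_i$ span the hyperplane $\one^\perp$, and their only relation is $\sum\nu_i=0$. The matrix $\lambda$ is skew-symmetric, its kernel consists of the vectors constant on cosets, and
\begin{equation}\label{eq:lnu}
\lambda\nu_i=n(e_{i+s}-e_i).
\end{equation}
A skew-symmetric matrix $t$ with $t\one=0$ and $t\nu_i\in\C(e_{i+s}-e_i)$ for all $i$ is a multiple of $\lambda$.
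\end{lemma}

\begin{proof}
The Fourier transform of $\nu_0$ is $-(1-\zeta)(1-\zeta^k)$, which vanishes at no $n$-th root of unity except $1$. This gives the first claim.

Let $\rho(r)=[r]-n/2$ for $r\ne0$ and $\rho(0)=0$. This function is odd, and $\lambda_{lj}=\rho(j-l)+\rho(k'(j-l))$. Hence $\lambda$ is skew-symmetric and $\lambda\one=0$. We have $\rho(r+1)-\rho(r)=1-\frac n2(\delta_{r,0}+\delta_{r,-1})$. With $r=i-l$, the two summands of $\lambda$ therefore contribute
$$-\tfrac n2(\delta_{r,0}+\delta_{r,-1}-\delta_{r,-k}-\delta_{r,-s})\quad\text{and}\quad-\tfrac n2(\delta_{r,0}+\delta_{r,-k}-\delta_{r,-1}-\delta_{r,-s})$$
to $(\lambda\nu_i)_l$. This proves (\ref{eq:lnu}). It follows that
\begin{equation}\label{eq:pair}
\langle\nu_l,\lambda\gamma\rangle=n(\gamma_l-\gamma_{l+s})
\end{equation}
for every vector $\gamma$, which determines the kernel.

Finally write $t\nu_i=c_i\lambda\nu_i$. Skew-symmetry gives $(c_i-c_{i-1})\langle\nu_{i-1},\lambda\nu_i\rangle=0$. The entry of $\nu_{i-1}$ at $i$ is positive and its entry at $i+s$ is not, so the pairing is nonzero. Hence all $c_i$ are equal.
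\end{proof}

Let $\vartheta(u)=\sum_{m\in\Z}(-u)^m\kappa^{n^2m(m-1)/2}$. The algebra $Q(\kappa,v)$ has generators $z_l$ and relations
\begin{equation}\label{eq:FO}
r_{ij}=\sum_{\substack{0\le\alpha,\beta<n\\ k\alpha+\beta\equiv j-i}}
\frac{v^{\alpha-\beta}\kappa^{\alpha\beta}\,\vartheta(\kappa^{n(\alpha+\beta)})}
{\vartheta(v^{-n}\kappa^{n\alpha})\,\vartheta(v^n\kappa^{n\beta})}\;z_{i+k\alpha}z_{i+\beta}.
\end{equation}
For complex $\kappa=e^{2\pi i\eta/n}$ and $v=e^{2\pi i\tau}$, these are the relations \cite[(1-1)]{CKS} of $Q_{n,k}(\C/(\Z+\Z\eta),\tau)$, with the $i$-th generator renamed $z_{ki}$. Indeed the function $\theta_\alpha(\tau)$ used there is a multiple of $e^{\pi i\alpha/n}v^\alpha\kappa^{\alpha(\alpha-n)/2}\vartheta(v^n\kappa^{n\alpha})$, by a factor depending only on $\eta$.

Suppose $v^n\ne1$. A term with $\alpha,\beta>0$ has order at least $\min(\alpha\beta,(n-\alpha)(n-\beta))$ in $\kappa$. The other terms show that $Q(0,v)$ is the toric algebra with relations
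$$z_iz_j=v^{\lambda_{ij}}z_jz_i .$$
The terms of first order are $\kappa z_{i+k}z_{i+1}$ in $r_{i,i+s}$ and $-\kappa z_{i-k}z_{i-1}$ in $r_{i,i-s}$.

\subsection{Derived categories and Koszul duality}
For a quadratic algebra $Q$ with dual $Q^!$, let $\Cc(Q)$ be the directed category with objects $0,\dots,n-1$ and with $\Hom(j,j+r)=Q^!_r$, placed in degree $r$. We denote by $\xi_l$ the basis of $V=Q^!_1$ dual to the $z_l$.

\begin{prop}\label{p:B}
Let $v_0\in\C^*$ with $v_0^n\ne1$. The algebras $Q(\kappa,v)^!$ form a flat family near $(0,v_0)$. For $\kappa\in\Lambda_+$ and $v\in v_0+\Lambda_+$, the $\Lambda$-algebra $Q=Q(\kappa,v)$ is noetherian, Koszul and regular, and $\mathbf D^b(\qgr Q)\simeq D(\Cc(Q))$.
\end{prop}

\begin{proof}
For complex parameters with $\tau$ not torsion, $Q^!$ has Hilbert series $(1+t)^n$ \cite[Theorem 1.2]{CKS}. These parameters are dense, and the same Hilbert series occurs at $(0,v_0)$. Flatness follows by semicontinuity.

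Over $\Lambda_0$, Nakayama's lemma applied to the bar complex shows that $Q^!$ remains Koszul. It also remains Frobenius. So $Q$ is Koszul and regular, with Hilbert series $(1-t)^{-n}$. A graded one-sided ideal of $Q$ reduces to an ideal of the noetherian algebra $Q(0,v_0)$ with the same Hilbert series, so $Q$ is noetherian.

For a noetherian regular algebra with Gorenstein parameter $n$, the objects $\O,\dots,\O(n-1)$ form a full strong exceptional collection (\cite{MM}; the proof in \cite[\S2.4]{AKO1} also applies). By Koszulness the dual collection has $\Cc(Q)$ as its category of extensions, and higher products vanish for degree reasons.
\end{proof}

\subsection{Deformations of the toric limit}\label{ss:deform}
Let $\Cc_0=\Cc(Q(0,v_0))$. Give $\xi_l$ the {\it weight} $e_l-\frac1n\one$. The weight of an operation is the sum of the weights of its inputs minus the weight of its output. This grading comes from the torus $\mathbb T=(\C^*)^n/\C^*$ of automorphisms of $\Cc_0$.

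\begin{lemma}\label{l:HH}
For $v_0$ outside a finite set, $\HH^1(\Cc_0)$ is the Lie algebra of $\mathbb T$, and $\HH^2(\Cc_0)$ is the direct sum of:
\begin{itemize}
\item in weight $0$, the space of skew-symmetric matrices $t$ with $t\one=0$, which vary the commutation factors;
\item a line in each weight $\nu_i$, which adds a multiple of $z_{i+1}z_{i+k}$ to the relation between $z_i$ and $z_{i+s}$;
\item only if $h=2$, a line in each weight $e_a+e_{a+d}-e_i-e_{i+d}$ with $a\not\equiv i\bmod d$.
\end{itemize}
If the class of weight $\nu_i$ extends to the first-order deformation given by $t$, then $t\nu_i\in\C(e_{i+s}-e_i)$.
\end{lemma}

\begin{proof}
Write $Q=Q(0,v_0)$. The Koszul resolution computes $\HH^*(\Cc_0)$ by a complex whose $p$-cochains are sequences $(\varphi_0,\dots,\varphi_{n-1-p})$ in $Q_p\otimes Q^!_p$. Its differential is
$$(d\varphi)_j=\mathbf e\,\varphi_{j+1}-(-1)^p\varphi_j\,\mathbf e,\qquad \mathbf e=\textstyle\sum z_l\otimes\xi_l .$$
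A weight $\gamma\in\one^\perp$ occurs only if all $\gamma_l\ge-1$, so there are finitely many weights. Let $J=\{l:\gamma_l=-1\}$. The monomials of weight $\gamma$ are obtained from the lowest one, which has $p=|J|$, by multiplying by the anticommuting elements $\eta_l=z_l\otimes\xi_l$ for $l\notin J$. Left and right multiplication by $\eta_l$ differ by the usual sign and a factor $c_l=v_0^{\pm(\lambda\gamma)_l}$. Thus
$$d=\textstyle\sum_{l\notin J}\eta_l\wedge(\partial_1-c_l\partial_0),$$
where $\partial_1$ and $\partial_0$ delete the first and the last term of a sequence.

Identify sequences of length $n-p$ with $H^1(\PP^1,\O(p-n-1))$, so that $\partial_0,\partial_1$ are the two coordinates. Our complex is then $H^1$ of a Koszul complex of negative vector bundles on $\PP^1$. If the $c_l$ are not all equal, the linear forms $\partial_1-c_l\partial_0$ have no common zero and the complex is exact. If they are all equal, the cohomology is $\bigwedge^{p-|J|}\C^{n-1-|J|}$.

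After excluding finitely many roots of unity $v_0$, equality means that $(\lambda\gamma)_l$ is independent of $l\notin J$. The common value is zero, because $\langle\gamma+\one,\lambda\gamma\rangle=0$. Only $|J|\le2$ matters for $p\le2$. If $J$ is empty then $\gamma=0$. If $|J|=1$ then $\lambda\gamma=0$, which is impossible because cosets have at least two elements.

Let $J=\{i,j\}$, ordered so that $\lambda\gamma=cn(e_j-e_i)$ with $c\ge0$. If $c=0$, then $\gamma$ is constant on cosets, and we get the third item. If $c>0$, then (\ref{eq:pair}) with $l=i$ reads $c((\nu_i)_j+1)=-1-\gamma_{i+s}$. The left side is nonnegative and the right side is nonpositive, so $j=i+s$.

Hence $\gamma-c\nu_i$ is constant on cosets. The constants have sum zero, and the one on the coset of $i$ is $c-1$. Every other coset contains an index where $\nu_i$ vanishes, so its constant is a nonnegative integer. Therefore $c=1$ and $\gamma=\nu_i$.

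For the last claim, use the same complex over the dual numbers. A cocycle of weight $\nu_i$ satisfies $\varphi_{j+1}=c_l\varphi_j$ for every $l\notin J$, and this condition is not empty since $n\ge4$. So $(t\nu_i)_l$ is independent of $l\notin J$, and it vanishes as before.
\end{proof}

When $h=2$ we have $s=d$, and $\xi_l\mapsto\xi_{l+d}$ is an involution $\iota_0$ of $\Cc_0$. Choose a Kuranishi slice that is invariant under $\mathbb T$, and also under $\iota_0$ when $h=2$. It has the following usual properties.
\begin{itemize}
\item It is the zero locus of an equivariant formal map $\HH^2\to\HH^3$ without linear term.
\item Every deformation of $\Cc_0$ is induced by a point of the slice. The coordinates of this point are equivariant power series in the variations of the structure constants, and their linear part is the Hochschild class.
\item The point is unique up to elements of $\mathbb T$ congruent to the identity.
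\end{itemize}
We write the coordinates as $(t,\varepsilon_i,u)$, following the three items of Lemma \ref{l:HH}.

\begin{lemma}\label{l:inv}
Let $h=2$. Suppose a deformation has an automorphism whose reduction exchanges the lines $\C\xi_l$ and $\C\xi_{l+d}$ and has scalar square on $V$. Then $u=0$.
\end{lemma}

\begin{proof}
The reduction is $\xi_l\mapsto a_l\xi_{l+d}$, with $a_la_{l+d}$ independent of $l$. Since $\lambda_{l,l+d}=0$, the elements $z_l,z_{l+d}$ commute and $\xi_l,\xi_{l+d}$ anticommute. So the reduction acts by $-1$ on $z_az_{a+d}\otimes\xi_i\xi_{i+d}$. By uniqueness, each component of $u$ satisfies $-u=gu$ with $g\equiv1$, and hence vanishes.
\end{proof}

\begin{theo}\label{t:rec}
Let $v_0$ be as in Lemma \ref{l:HH}, with $v_0^n\neq1$, and let $\Cc$ be a deformation of $\Cc_0$ over $R=\C[[\delta,y]]$. Suppose that $\Cc/y\cong\Cc(Q(0,v_0e^\delta))$, that $u=0$, and that $\varepsilon_i\in y^NR^*$ for all $i$ and some $N\ge1$. Then $\Cc\cong\Cc(Q(\kappa,v))$, with $\kappa\in y^NR^*$ and $v\equiv v_0e^\delta\bmod y$.
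\end{theo}

\begin{proof}
Put $P=\prod\varepsilon_i$. By Lemma \ref{l:lin}, the obstruction of weight $\nu_i$ has the form $\varepsilon_if_i(t,P)$ on the locus $u=0$. Over an integral domain in which all $\varepsilon_i\ne0$, we get $f_i(t,P)=0$ for all $i$. By the last claims of Lemmas \ref{l:HH} and \ref{l:lin}, the common kernel of the derivatives $\partial_tf_i(0)$ lies in $\C\lambda$. Choose a linear form $t_0$ with $t_0(\lambda)=1$. By the implicit function theorem, $t$ is then determined by $t_0$ and $P$.

This applies to $\Cc$. It also applies to $\Cc(Q(\kappa,v_0e^{\delta'}))$ over $\C[[\delta',\kappa]]$. There $\varepsilon_i$ is $\kappa$ times a unit, by the first-order terms of (\ref{eq:FO}). Also $u=0$ by Lemma \ref{l:inv}, since the relations are invariant under shifting the indices.

For the second family, $(\delta',\kappa)\mapsto(t_0,P^{1/n})$ is an invertible formal change of variables. So there are $\delta'\in\delta+yR$ and $\kappa\in y^NR^*$ for which the two families have the same $t_0$ and $P$, and hence the same $t$. Their coordinates $\varepsilon_i$ then differ by units with product $1$. By Lemma \ref{l:lin} and the divisibility of $R^*$, an element of $\mathbb T(R)$ removes this difference.
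\end{proof}

\section{Categories of Lagrangian vanishing cycles}

\subsection{Vanishing cycles in a partial compactification}\label{ss:def}
Give $X$ the K\"ahler potential $\phi_0=\log\sum|x_l|^{2/n}$, as in \cite{NU}. The critical points of $W$ are $e^{-2\pi ij/n}\one$, for $0\le j<n$. Let $\Gamma_j$ be the thimbles over the segments joining $0$ to the critical values. The vanishing cycles $L_j=\partial\Gamma_j$ are spheres of dimension $n-2\ge2$, which we perturb to be transverse. Fix a compact neighborhood $K$ of the thimbles, invariant under permutations of the coordinates.

\begin{defi}
A {\sf partial compactification} of $X$ is a smooth variety $Y\supset X$, projective over an affine variety, with an effective ample divisor $A$ whose support is $Y\setminus X$. We require that $W$ extend without new critical points, and that the invariant volume form of $X$ extend without zeros or poles.
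\end{defi}

A K\"ahler form in the class $c[A]$ is {\it adapted} if its potential on $X$ is $-c\log\|s_A\|^2$, for some metric on $\O(A)$, and equals a positive multiple of $\phi_0$ on $K$. Such forms exist. Start from a metric of positive curvature whose potential $\phi_1$ is exhausting on $X$. On $\{\phi_1\le C+2\}$, replace $\phi_1-C$ by a regularized maximum of $\phi_1-C$ and $\epsilon\phi_0$, with $C$ large and then $\epsilon$ small. For an adapted form, the thimbles of $W:Y\to\C$ are the $\Gamma_j$.

The {\it weight} of a point of $L_j\cap L_{j'}$ is the variation of $\theta=(\arg x_l/2\pi)_l$ along a path that joins the two critical points through that point, inside $\Gamma_j\cup\Gamma_{j'}$. The weight $\gamma(\beta)$ of a polygon of class $\beta$ is then the class of its boundary in $H_1(X)$. Equivalently, $\gamma(\beta)_l=\beta\cdot\operatorname{div}x_l$.

Let $B_0=\pm\sum_{a<b}\lambda_{ab}\,d\theta_a\wedge d\theta_b$, with a sign to be fixed below. Suppose its class extends to a class $B\in H^2(Y,\Q)$. Represent $B$ by a form that equals $B_0+d\alpha$ on $X$, with $\alpha=0$ on $K$. As in \cite[\S4.8]{AKO1}, choose a primitive of $B$ on each thimble. Let $B(\beta)$ be $\int_\beta B$ minus the integral of these primitives over $\partial\beta$. After rescaling the generators by their actions, a polygon is counted with the factor
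\begin{equation}\label{eq:wt}
y^{A\cdot\beta}e^{\hbar B(\beta)},\qquad y=T^ce^b .
\end{equation}

The category $\FS(Y,W)$ is the directed category of the $L_j$ in the fiber $W^{-1}(0)\subset Y$. The maximum principle keeps holomorphic polygons in a compact set. When $Y$ is affine the fiber is exact, and the construction is that of \cite{Se1}. In general the fiber contains rational curves, and we use the virtual counts of \cite{FOOO,Fu} for the given complex structure.

The $L_j$ are graded and spin. They are unobstructed, because $H^2(L_j)=0$ for $n>4$ and discs have negative expected dimension for $n=4$. Their bounding cochains are unique, because $H^1(L_j)=0$. We use the following standard features of the construction.
\begin{itemize}
\item[(F1)] Each operation is a sum, over classes $\beta$, of the factor (\ref{eq:wt}) times an operation independent of $y$ and $\hbar$. Only sums of classes of holomorphic curves occur, finitely many for each value of $A\cdot\beta$. The $A_\infty$-relations hold class by class.
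\item[(F2)] Changes of auxiliary data, and Hamiltonian isotopies supported in $X$, induce quasi-isomorphisms of the same form.
\item[(F3)] Let $A'$ be an effective ample divisor disjoint from $X$. Every class that occurs has $A'\cdot\beta\ge0$, with equality exactly for curves disjoint from $A'$. The terms with $A'\cdot\beta=0$ compute Floer cohomology and its product in the exact manifold $W^{-1}(0)\setminus A'$.
\end{itemize}

\subsection{Structure of the proof of Theorem \ref{main}}
For each $i$ we add one divisor to $X$, by a modification familiar from cluster varieties \cite{GHK}. The monomials $x^\chi$ with $\langle\chi,\nu_i\rangle=0$ have a basis $r=x_{i+s}/x_i,\ r_1,\dots,r_{n-3}$. Put $p=1/x_i$ and $q=x_i+x_{i+s}$, and let
$$X_i=\{pq=1+r\}\subset\C^2\times(\C^*)^{n-2}.$$
This is a smooth affine variety, and $X=\{p\ne0\}$. The divisor $\{p=0\}$ is irreducible, and $x_l$ has order $(\nu_i)_l$ along it. So $W$ is regular on $X_i$, with $\partial W/\partial q=1$ along $\{p=0\}$. The volume form is $r^{-1}dp\wedge dq\wedge\bigwedge d\log r_a$. Thus $X_i$ is a partial compactification.

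The form $\sigma=\sum_{a<b}\lambda_{ab}\,d\log x_a\wedge d\log x_b$ is also regular on $X_i$. Indeed, by (\ref{eq:lnu}) its only term involving $d\log p$ is a multiple of $d\log p\wedge d\log r=r^{-1}dp\wedge dq$.

In \S\ref{ss:one} we show that, with a B-field, the divisor added in $X_i$ produces a nonzero deformation of weight $\nu_i$. In Chapter 4 we construct a partial compactification that contains all the $X_i$ and to which $\sigma$ extends. Theorem \ref{t:rec} then identifies its category.

\subsection{Adding one divisor}\label{ss:one}
Extend the sequence of graded spheres by $L_{j+n}=L_j[-2]$. We need two known results about their full Fukaya category, without B-field.

\begin{theo}\label{t:known}
{\rm(a) (Sheridan \cite{Sh1}; Nohara--Ueda \cite[\S\S2, 3, 5]{NU})} In the fiber $W^{-1}(0)\subset X$, the group $HF^*(L_j,L_{j+r})$ is $\bigwedge^rV$ placed in degree $r$, for $0<r<n$. The product is the wedge product, and $V$ has a basis $\xi_l$ of weights $e_l-\frac1n\one$.

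{\rm(b) (Sheridan--Smith \cite[\S3.4]{SS}; see also \cite[\S2.4]{GHHPS})} The curves in $W^{-1}(0)\subset X_i$ that meet $\{p=0\}$ once define a first-order deformation of this $A_\infty$-category, whose class is $\pm z^{\one+\nu_i}$. In particular, in a minimal model whose quadratic relations are undeformed, the monomial $z^{\one+\nu_i}$ occurs in the coefficient of the unit in $m_n(\sum z_l\xi_l,\dots,\sum z_l\xi_l)$.
\end{theo}

Let us match (b) with its source. The fiber in $X$ is an $n$-fold cover of the pair of pants, and \cite{NU} identifies the $L_j$ with the lifts of Sheridan's immersed sphere. These isomorphisms persist in $X_i$, since $H^1(L_j)=0$. The vector $\one+\nu_i$ has nonnegative entries, sum $n$, and exactly two zeros. It therefore indexes a boundary divisor in the Greene--Plesser compactification of this cover, and $\{p=W=0\}$ is the open stratum of that divisor.

The class of this divisor is computed in \cite{SS} from the ring homomorphism that counts discs with prescribed tangency to the coordinate hyperplanes. It sends simple contact with $\{x_l=0\}$ to $\pm z_l$. This first-order count takes place in an affine variety. It is unchanged by deformation of the K\"ahler form, and needs none of the hypotheses made in \cite{SS} about compact Fukaya categories.

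Now turn on the B-field. On a lift of a thimble to the universal cover of $X$, with critical point at $\theta^0$, use the primitive $\frac12B_0(\theta-\theta^0,d\theta)$. Rescale each generator using the $B_0$-area of the triangle that it forms with its two critical points. For a polygon in $X$, Stokes' theorem then identifies $B(\beta)$ with the $B_0$-area of the rectilinear polygon spanned by the lifted critical points.

So the differential is unchanged, and $\xi_a\xi_b$ is multiplied by $e^{\pm\hbar\lambda_{ab}/2}$. We fix the sign of $B_0$ so that
\begin{equation}\label{eq:toric}
\FS(X,W)\cong\Cc(Q(0,e^\hbar)).
\end{equation}

\begin{prop}\label{p:first}
For $e^\hbar$ outside a finite set, the triangles of weight $\nu_i$ in $\FS(X_i,W)$ define a nonzero class in $\HH^2(\Cc(Q(0,e^\hbar)))$.
\end{prop}

\begin{proof}
Work over the ring of entire functions of $\hbar$. Filtering by the intersection number with $\{p=0\}$, we transfer the Fukaya category of the $L_j$ in $X_i$ to a minimal model on the spaces of Theorem \ref{t:known}(a). All operations have weights in $\Z_{\ge0}\nu_i$.

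Write $V_j=\Hom(L_j,L_{j+1})$, and let $\mathrm{Rel}_j\subset V_j^*\otimes V_{j+1}^*$ be the image of the transpose of $m_2$. The weight of a term of $m_2$ has no entry below $-1$, so only the weights $0$ and $\nu_i$ occur. Hence $\mathrm{Rel}_j$ is spanned by the toric relations, with one extra term $\varphi_jz_{i+1}z_{i+k}$ in the relation between $z_i$ and $z_{i+s}$. The $\varphi_j$ are the components of the cocycle in Lemma \ref{l:HH}. Associativity makes consecutive ones equal up to a unit.

Suppose that $\varphi_0$ vanishes identically. Then all the relations are toric. The product $m_r$ of elements of $V_j,\dots,V_{j+r-1}$ has degree $2$. For $r\le n$ it therefore vanishes unless $r=2$ or $r=n$, and for $r=n$ it is a multiple of the unit. Let $\Phi_j\in V_j^*\otimes\dots\otimes V_{j+n-1}^*$ be this multiple. The $A_\infty$-relation with $n+1$ inputs says that
$$\Phi_jz_l=\pm z_l\Phi_{j+1}\quad\text{in }Q(0,e^\hbar).$$
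Let $a_j$ be the coefficient of $z^{\one+\nu_i}$ in $\Phi_j$. We have $z_lz^{\one+\nu_i}=e^{\hbar(\lambda\nu_i)_l}z^{\one+\nu_i}z_l$. Taking $l=i$ and $l=i+s$, and using (\ref{eq:lnu}), we get
$$a_j=\pm e^{-n\hbar}a_{j+1}=\pm e^{n\hbar}a_{j+1}.$$
So every $a_j$ vanishes identically. At $\hbar=0$ this contradicts Theorem \ref{t:known}(b).

Thus $\varphi_0$ is a nonzero finite combination of exponentials $e^{\hbar a}$. The exponents $a$ differ by rational numbers, since $B$ is rational and all the triangles have the same weight. So $e^\hbar$ takes finitely many values on the zeros of $\varphi_0$.
\end{proof}

\section{Mirrors of elliptic projective spaces}

\subsection{Spectral sheaves}
Let $U_0,U_1,U_2$ be coordinates on $\PP^2$, and let $\Delta=\Delta_0+\Delta_1+\Delta_2$ be the coordinate triangle. Let $\mu_n$ act with weights $(0,-1,k)$. All sheaves and all $\Ext$ groups on $\PP^2$ will be equivariant. Such sheaves come from modules graded by $\Z\oplus\Z/n$. We write $F_{a,l}$ for the invariant direct image on $\PP^2/\mu_n$ of the twist of $F$ by $(a,l)$.

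For $x\in X$, let $F_x$ be the sheaf with generators $\psi_l$ of bidegree $(0,l)$ and relations
\begin{equation}\label{eq:Kast}
U_1\psi_{l+1}-U_2\psi_{l-k}=x_lU_0\psi_l .
\end{equation}
The determinant of this system is an invariant form of degree $n$. Since $\prod x_l=1$, its restriction to $\Delta$ is independent of $x$. It has one free orbit of simple zeros on each of $\Delta_1$ and $\Delta_2$. On $\Delta_0$, where the stabilizer is $\mu_d$, it equals $\pm(U_1^h-U_2^h)^d$. Let $\cH$ be the affine space of invariant forms with this restriction.

In the lattice of invariant monomials, the Newton triangle of $f\in\cH$ has normalized area $n$ and sides of lengths $1,1,d$. It has $g=(n-d)/2\ge1$ interior points. A triangle with a primitive side is not a nontrivial Minkowski sum. Hence $C_f=\{f=0\}/\mu_n$ is an integral curve of arithmetic genus $g$, for every $f\in\cH$.

Let $M$ be the moduli space of pure one-dimensional sheaves $F$ with Fitting support in $\cH$ and with
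$$\chi(F_{a,l})=a+1\quad\text{for all }a,l .$$
The sheaves $F_x$ satisfy these conditions. Each $F_{a,l}$ is torsion-free of rank one on $C_f$, so $F$ is stable. Simpson's construction \cite{Si}, applied to the skew group algebra over $\PP^2/\mu_n$, shows that $M$ is projective over $\cH$. It is a fine moduli space because $\chi(F_{0,0})=1$.

The numerical condition forces $F|_\Delta$ to be a sum of $d+2$ distinct simple sheaves. There is one on $\Delta_1$, one on $\Delta_2$, and one on $\Delta_0$ for each character of $\mu_d$. A {\it framing} is a choice of generators $\psi_l$ of $F|_{\Delta_0}$ with $U_1\psi_{l+1}=U_2\psi_{l-k}$. Framed sheaves form a principal bundle $\tM\to M$ under the torus $\mathbb S=(\C^*)^d/\C^*$.

Let $\Theta_l$ be the determinantal locus $\{H^0(F_{-1,l})\ne0\}$, and put $D_i=\Theta_{i+1}$. We use the same letters for their pull-backs.

\begin{lemma}\label{l:M}
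The space $M$ is smooth, the line bundle $\O(\sum D_i)$ is ample, and $x\mapsto F_x$ identifies $X$ with $\tM\setminus\bigcup D_i$.
\end{lemma}

\begin{proof}
We argue as in \cite{Mu}. Allow the support to vary among all invariant curves missing the vertices of $\Delta$. The resulting space is smooth, since $\Ext^2(F,F)=\Hom(F,F(-\Delta))^*=0$. The positions of the summands of $F|_\Delta$ define a map to $(\C^*)^{d+2}$, of which $M$ is a fiber. Its differential is $\Ext^1(F,F)\to\Ext^1(F,F|_\Delta)$, with cokernel $\Ext^2(F,F(-\Delta))=\C$. The rank is constant, so $M$ is smooth.

Put $\mathcal L_a=\det R\Gamma(\PP^2,F(a-1))$. Simpson's polarization is a power of $\mathcal L_b^{a}\otimes\mathcal L_a^{-b}$, for suitable $b\gg a\gg0$. Restriction to a line shows that $\mathcal L_{a+1}\otimes\mathcal L_a^{-1}$ is independent of $a$. So the polarization is a positive power of $\mathcal L_0^{-1}=\O(\sum D_i)$.

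If $H^*(F(-1))=0$, then $F$ has a canonical resolution by an $n\times n$ matrix of linear forms \cite{Be}. Equivariance gives it the shape (\ref{eq:Kast}), with arbitrary coefficients. They are all nonzero because the support misses the vertices. A framing fixes the $\psi_l$ and normalizes the coefficients of $U_1$ and $U_2$. The support condition then says that $\prod x_l=1$.
\end{proof}

The torus $\mathbb S$ acts on $X$ by rescalings of the $x_l$ that are constant on cosets. Define functions $w_j$ on $\tM$, for $j\in\Z/d$, by
$$(U_1^h-U_2^h)\psi_l\equiv w_{l+k}\,U_0U_2^{h-1}\psi_{l+k}\pmod{U_0^2},$$
using any lifts of the $\psi_l$. Iterating (\ref{eq:Kast}) $h$ times shows that, on $X$, the function $w_j$ is the sum of the $x_l$ over the coset $j$. Thus $W=\sum w_j$ extends to $\tM$. The torus $\mathbb S$ acts on $(w_j)$ as the group of all rescalings with product $1$.

Near a point of its support on $\Delta_0$, set $U_2=1$ and $\upsilon=U_1^h-1$. Then $F$ is the cokernel of a $d\times d$ matrix
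\begin{equation}\label{eq:loc}
\upsilon\cdot\mathrm{Id}-U_0\Psi(U_0),
\end{equation}
where $\Psi(0)$ is a cyclic matrix whose entries are the $w_j$, up to nonzero constants. So $H=\prod w_j$ depends only on $f$. When $H\ne0$, the curve $\{f=0\}$ has an ordinary $d$-fold point there, and $\mu_d$ permutes its branches freely.

\subsection{The divisors at infinity}

\begin{lemma}\label{l:theta}
The space $M$ is irreducible, and its general fiber over $\cH$ is $\Pic^g(C_f)$. The $D_i$ are distinct prime divisors, each dominating $\cH$. On $\tM$,
\begin{equation}\label{eq:div}
\operatorname{div}x_l=\textstyle\sum_i(\nu_i)_lD_i .
\end{equation}
\end{lemma}

\begin{proof}
The connected group $\Pic^0(C_f)$ acts on the fiber over $f$, and no orbit lies in $\Theta_l$. Indeed, if a torsion-free sheaf of rank one has $h^0=h^1>0$, twisting by the difference of two general smooth points lowers both numbers. It follows that $X$ is dense in $\tM$, so $M$ is irreducible. A prime divisor that does not dominate $\cH$ is a component of the preimage of its image, so it contains an orbit. Hence every component of $\Theta_l$ dominates $\cH$.

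For general $f$, the curve $C_f$ is smooth, by Bertini's theorem and (\ref{eq:loc}). It meets the image of $\Delta$ in three points $p_0,p_1,p_2$. Multiplication by $U_a$ identifies each $F_{b,l}$ with the twist by $-p_a$ of its target. So $F$ is determined by the line bundle $F_{0,0}$. Conversely, a line bundle of degree $g$ gives a point of $M$, by pulling it back to the normalization of $\{f=0\}$, which is \'etale over $C_f$, and pushing forward. The fiber is therefore $\Pic^g(C_f)$, and the $\Theta_l$ restrict to the translates of a theta divisor by $l(p_1-p_0)$.

These translates are distinct if $p_1-p_0$ has order exactly $n$. Since $n(p_1-p_0)$ is the divisor of $(U_1/U_0)^n$, this is equivalent to the irreducibility of $\{f=0\}$. If that curve had $r\ge2$ components, they would be permuted transitively. Their pairwise intersection numbers would add up to $n^2(r-1)/2r\ge n^2/4$. But the only singularities are $h$ ordinary $d$-fold points, which account for at most $n(d-1)/2<n^2/4$. So the $D_i$ are distinct prime divisors.

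Locally on $\tM$, represent $R\Gamma(F_{0,l})$ by an $m\times(m+1)$ matrix. Adjoining the row that evaluates a section on $\Delta_0$ gives a square matrix whose determinant defines $\Theta_l$. Evaluating on $\Delta_2$ gives $\Theta_{l-k}$ instead. The value of $\psi_l$ on $\Delta_0$ is fixed by the framing. By Cramer's rule, its value on $\Delta_2$ has divisor $\Theta_{l-k}-\Theta_l$. Restricting (\ref{eq:Kast}) to $\Delta_2$ now gives
$$\operatorname{div}x_l=(\Theta_{l+1-k}-\Theta_{l+1})-(\Theta_{l-k}-\Theta_l),$$
which is (\ref{eq:div}).
\end{proof}

By Lemma \ref{l:lin} there is a rational character whose value on $\nu_a$ is $\delta_{a,i}-\frac1n$. Subtracting its shift by $s$, we get an $\mathbb S$-invariant rational character $\chi_i$ with
\begin{equation}\label{eq:chi}
\operatorname{div}x^{\chi_i}=D_i-D_{i+s}\ \text{ on }M,\qquad\langle\chi_i,\nu_i\rangle=1 .
\end{equation}

\begin{lemma}\label{l:chart}
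The volume form of $X$ extends to $\tM$ without zeros or poles, and $\tM\setminus\bigcup_{a\ne i}D_a\cong X_i$. The form $\sigma$ descends to a regular form on $M$.
\end{lemma}

\begin{proof}
Write $\tM_i=\tM\setminus\bigcup_{a\ne i}D_a$. By (\ref{eq:div}), the function $p$ is regular on $\tM_i$, and $r,r_1,\dots,r_{n-3}$ are invertible. The function $q=W-\sum_{l\ne i,i+s}x_l$ is regular as well. So the identity of $X$ extends to a morphism $\tM_i\to X_i$. In particular the volume form has no pole along $D_i$.

Contracting with the action of $\mathbb S$ gives a top form on $M$ with divisor $\sum c_iD_i$, where $c_i\ge0$. On a general fiber this is an effective canonical divisor of an abelian variety. Hence all $c_i=0$.

It follows that $\tM_i\to X_i$ is \'etale and birational, so it is an open embedding. By (\ref{eq:chi}), the divisor $\sum D_a-D_i+D_{i+s}$ is ample on $M$, so $\tM_i$ is affine. Its complement in $X_i$ is therefore empty or of pure codimension one. It is a proper subset of the irreducible divisor $\{p=0\}$, so it is empty.

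The form $\sigma$ is regular on every $X_i$, and these cover $\tM$ outside codimension two. It descends to $M$ because $\lambda$ annihilates the vectors that are constant on cosets.
\end{proof}

\subsection{The critical points}

\begin{lemma}\label{l:crit}
The map $(w_j):\tM\to\C^d$ is a submersion outside $X$, and also along $\{H=0\}$.
\end{lemma}

\begin{proof}
At a critical point in $X$ there are constants $c_j$ with $c_jx_l=1$ for all $l$ in the coset $j$. So $H\ne0$ there.

For an arbitrary point $F$, the deformations trivialized along $\Delta$ form $\Ext^1(F,F(-\Delta))$, and they give tangent vectors to $\tM$. In the presentation (\ref{eq:loc}), the variation of $\Psi(0)$ is the first map in the exact sequence
\begin{multline*}
\Ext^1(F,F(-\Delta))\to\Ext^1(F,F(-\Delta)|_{\Delta_0})=\C^d\\
\to\Ext^2(F,F(-\Delta-\Delta_0))\to\Ext^2(F,F(-\Delta))\to0 .
\end{multline*}
By Serre duality, its cokernel is dual to $\Hom(F,F(\Delta_0))/\C$.

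At a critical point there is therefore a nonconstant rational function $a$ on $C_f$ that maps each $F_{b,l}$ to $F_{b+1,l}$, where we regard $U_0$ as an inclusion. Suppose $F_{-1,l}$ had a nonzero section $\psi$. Then $\psi,a\psi,\dots,a^m\psi$ would be $m+1$ independent sections of $F_{m-1,l}$. But $h^0(F_{m-1,l})=m$ for large $m$. So $F$ lies on no $\Theta_l$, and the point is in $X$.
\end{proof}

\subsection{The mirror Landau--Ginzburg model}
If $d=1$ we take $\bar X=M=\tM$ and $A=\sum D_i$. For $d>1$ we must also compactify the orbits of $\mathbb S$.

\begin{prop}\label{p:X}
There is a partial compactification $(\bar X,A)$ containing $\tM$, to which $\sigma$ extends, and on which $W$ factors through a proper map as in Theorem \ref{main}. For some $N\ge1$ and every $i$, the divisor
$$A_i=A-N(D_i-D_{i+s})$$
is effective and ample, with support $\bar X\setminus X_i$. If $h=2$, the involution $\iota:x_l\mapsto x_{l+d}$ extends to $\bar X$ and preserves $A$.
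\end{prop}

\begin{proof}
Number the cosets by $1,\dots,d$. The zeros of $w_l$ on $\tM$ descend to a divisor $R_l\subset M$. By Lemma \ref{l:crit}, $\operatorname{div}H=\sum R_l$ has simple normal crossings. Put
$$X'=\{(F,w)\in M\times\C^d:\ w_1\cdots w_d=H(F)\}.$$
It is projective over the affine variety $\{\prod w_j=H\}\subset\cH\times\C^d$, with general fiber $\Pic^g(C_f)$. Over $\{H\ne0\}$ it is isomorphic to $\tM$.

Near a point of $M$ where $H=0$, write $H=\prod_{l\in I}y_l$, where $y_l$ is an equation of $R_l$. Then $X'$ is locally the product of a smooth variety with the toric variety
$$w_1\cdots w_d=\textstyle\prod_{l\in I}y_l .$$
Its cone is spanned by the vertices $(j,l)\in\{1,\dots,d\}\times I$ of a product of two simplices. These correspond to the divisors $G_{jl}=\{w_j=0\}\cap R_l$. Set
$$G=\textstyle\sum(j-l)^2G_{jl},\qquad \bar X=\operatorname{Proj}_{X'}\bigoplus_{m\ge0}\O(mG).$$
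Locally this is the subdivision with heights $(j-l)^2$, which is the staircase triangulation. Its maximal simplices are the monotone paths in $\{1,\dots,d\}\times I$, and they are unimodular. So $\bar X\to X'$ is a small resolution on which $G$ is relatively ample. The volume form is the Poincar\'e residue of a nowhere vanishing form on $M\times\C^d$, so it has no zeros or poles on $\bar X$.

The complement of the support of $G$ is the chart of the simplex $\{(l,l):l\in I\}$. There the functions $w_l/y_l$ for $l\in I$ and $w_j$ for $j\notin I$ are invertible coordinates with product $1$. This identifies the complement with $\tM$.

The chart of a path has coordinates $t_{jl}$ indexed by the cells of the path, and $w_j=\prod_lt_{jl}$. A path has $d+|I|-1<2d$ cells, so some $w_j$ is a single coordinate. That coordinate occurs in no other $w_{j'}$, so $dW\ne0$ on the chart. Together with Lemma \ref{l:crit}, this shows that all critical points of $W$ lie in $X$.

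Pull back $\sigma$ and the $D_a$ from $M$, and put $A=N\sum D_a+G$ with $N$ large. The claims about $A$ and $A_i$ follow from (\ref{eq:chi}) and Lemmas \ref{l:M} and \ref{l:chart}. Finally, when $h=2$, shifting the $\Z/n$-grading by $d$ induces $\iota$. It preserves every $w_j$ and every $R_l$, so it lifts to $\bar X$.
\end{proof}

\subsection{The product structures}
The class of $\sigma$ on $X$ is a nonzero multiple of the rational class $[B_0]$. Since $\sigma$ extends to $\bar X$, so does $[B_0]$, to a class $B\in H^2(\bar X,\Q)$. When $h=2$, we average $B$ over $\iota$. Let $S$ consist of the $n$-th roots of unity and the values excluded in Lemma \ref{l:HH} and, for each $i$, in Proposition \ref{p:first}.

Fix $\hbar_0\in\C$ with $v_0=e^{\hbar_0}\notin S$, and write $\hbar=\hbar_0+\delta$. By (F1), the category $\FS(\bar X,W)$ is defined over $R=\C[[\delta,y]]$. By (F3) and (\ref{eq:toric}), its reduction modulo $y$ has cohomology $\Cc(Q(0,v_0e^\delta))$.

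Homological perturbation gives a model $\Cc$ in which $\Hom(L_j,L_{j+r})$ is free over $R$ and concentrated in degree $r$. The properties of the classes $\beta$ are preserved, since they are additive. For degree reasons only $m_2$ is nonzero. So $\Cc$ is a deformation of $\Cc_0$ in the sense of \S\ref{ss:deform}.

\begin{lemma}\label{l:eps}
The deformation $\Cc$ has $\varepsilon_i\in y^NR^*$ for all $i$, and $u=0$.
\end{lemma}

\begin{proof}
By (\ref{eq:chi}), every class satisfies
$$A\cdot\beta=N\langle\chi_i,\gamma(\beta)\rangle+A_i\cdot\beta .$$
The coordinate $\varepsilon_i$ is a power series in the variations of the structure constants, and each of its monomials has total weight $\nu_i$. Since $A_i\cdot\beta\ge0$, each monomial is divisible by $y^N$. By (F3), only curves in $X_i$ contribute to the coefficient of $y^N$.

Set $\delta=0$. The curves in $X_i$ of weight zero lie in $X$, and they give $\Cc_0$ itself. The others have weights that are positive multiples of $\nu_i$. So only the linear term of the power series contributes. The coefficient of $y^N$ is thus the class of Proposition \ref{p:first}, which is nonzero.

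If $h>2$ there is no coordinate $u$. Let $h=2$. The involution $\iota$ preserves the complex structure, $A$, $B$ and each unperturbed thimble. The K\"ahler form may be averaged without changing (\ref{eq:wt}). By (F2), $\iota$ induces an automorphism of $\Cc$. Its reduction is the geometric action on Floer cohomology in $X$, which shifts the weights by $d$ and has scalar square on $V$. Lemma \ref{l:inv} gives $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The geometric statements are in Proposition \ref{p:X}. By Lemma \ref{l:eps} and Theorem \ref{t:rec}, there is an isomorphism over $R$
$$\Cc\cong\Cc(Q(\kappa,v)),\qquad \kappa\in y^NR^*,\quad v\equiv e^{\hbar_0+\delta}\bmod y .$$
Specializing $\delta$ to $\hbar-\hbar_0\in\Lambda_+$ and $y$ to $T^ce^b$, and applying Proposition \ref{p:B}, proves (a).

For (b), write $\kappa=\kappa_1^N$ with $\kappa_1\in yR^*$. The map $(\delta,y)\mapsto(\log(v/v_0),\kappa_1)$ is an invertible formal change of variables. It is therefore a bijection of $\Lambda_+\times(\Lambda_+\setminus0)$. Every nonzero element of $\Lambda_+$ is an $N$-th power, and also has the form $T^ce^b$. So every pair $(\kappa,v)$ with $v\equiv v_0$ is attained.
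\end{proof}

\section{Further remarks}

\subsection{Examples}
For the Sklyanin algebra $Q_{4,1}$ we have $d=2$ and $g=1$. The mirror is an elliptic threefold over the plane with coordinates $w_0=x_0+x_2$ and $w_1=x_1+x_3$. Its general fibers compactify the curves
$$x_0(w_0-x_0)\,x_1(w_1-x_1)=1,$$
and $W=w_0+w_1$. Thus the fibers of $W$ are open elliptic surfaces.

For $n$ odd and $k=n-2$, formula (\ref{eq:lnu}) shows that $\sigma$ is, up to a constant, inverse to the bracket $\{x_l,x_{l+1}\}=x_lx_{l+1}$. The flow of $W$ is then the Volterra lattice $\dot x_l=x_l(x_{l+1}-x_{l-1})$.

\subsection{Complex parameters and the mirror map}
The coefficients of (\ref{eq:FO}) lie in $\Q(v)[[\kappa]]$. For $\kappa=T$ and $v\in\C$ transcendental, the space of relations is therefore a generic point over $\Q$ of the complex family. So a very general complex algebra $Q_{n,k}(E,\tau)$ is obtained from one covered by Theorem \ref{main} through an abstract field isomorphism $\Lambda\cong\C$.

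For $n=3$, the parameters $E$ and $\tau$ are given by periods of the complexified K\"ahler class \cite{AKO2}. We expect the same in general, at least when $d=1$: one should have $v=e^\hbar$, and $\kappa=y$ up to a root of unity. We have not proved this.

\begin{thebibliography}{GHHPS}
\bibitem[Ab]{Ab} M. Abouzaid, {\it Morse homology, tropical geometry, and homological mirror symmetry for toric varieties}, Selecta Math. 15 (2009).
\bibitem[AKO1]{AKO1} D. Auroux, L. Katzarkov, D. Orlov, {\it Mirror symmetry for weighted projective planes and their noncommutative deformations}, Ann. of Math. 167 (2008).
\bibitem[AKO2]{AKO2} D. Auroux, L. Katzarkov, D. Orlov, {\it Mirror symmetry for Del Pezzo surfaces: vanishing cycles and coherent sheaves}, Invent. Math. 166 (2006).
\bibitem[Be]{Be} A. Beauville, {\it Determinantal hypersurfaces}, Michigan Math. J. 48 (2000).
\bibitem[CHL]{CHL} C.-H. Cho, H. Hong, S.-C. Lau, {\it Noncommutative homological mirror functor}, arXiv:1512.07128.
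\bibitem[CKS]{CKS} A. Chirvasitu, R. Kanda, S. P. Smith, {\it Elliptic R-matrices and Feigin and Odesskii's elliptic algebras}, arXiv:2006.12283.
\bibitem[Fu]{Fu} K. Fukaya, {\it Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, arXiv:1706.02131.
\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, {\it Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem[FU]{FU} M. Futaki, K. Ueda, {\it Tropical coamoeba and torus-equivariant homological mirror symmetry for the projective space}, arXiv:1001.4858.
\bibitem[GHHPS]{GHHPS} S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, {\it Integrality of mirror maps and arithmetic homological mirror symmetry for Greene--Plesser mirrors}, arXiv:2312.01949.
\bibitem[GI]{GI} T. George, G. Inchiostro, {\it Dimers and Beauville integrable systems}, arXiv:2207.09528.
\bibitem[GK]{GK} A. Goncharov, R. Kenyon, {\it Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
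\bibitem[GHK]{GHK} M. Gross, P. Hacking, S. Keel, {\it Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).
\bibitem[KO]{KO} R. Kenyon, A. Okounkov, {\it Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).
\bibitem[Ma]{Ma} M. Matviichuk, {\it Elliptic log symplectic brackets on projective bundles}, arXiv:2310.05284.
\bibitem[MPS]{MPS} M. Matviichuk, B. Pym, T. Schedler, {\it Creating quantum projective spaces by deforming $q$-symmetric algebras}, arXiv:2411.10425.
\bibitem[MM]{MM} H. Minamoto, I. Mori, {\it The structure of AS-Gorenstein algebras}, Adv. Math. 226 (2011).
\bibitem[Mu]{Mu} S. Mukai, {\it Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984).
\bibitem[NU]{NU} Y. Nohara, K. Ueda, {\it Homological mirror symmetry for the quintic 3-fold}, Geom. Topol. 16 (2012).
\bibitem[OF]{OF} A. Odesskii, B. Feigin, {\it Sklyanin elliptic algebras}, Funct. Anal. Appl. 23 (1989).
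\bibitem[Se1]{Se1} P. Seidel, {\it Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.
\bibitem[Se2]{Se2} P. Seidel, {\it Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem[Sh1]{Sh1} N. Sheridan, {\it On the homological mirror symmetry conjecture for pairs of pants}, J. Differential Geom. 89 (2011).
\bibitem[Sh2]{Sh2} N. Sheridan, {\it Homological mirror symmetry for Calabi--Yau hypersurfaces in projective space}, Invent. Math. 199 (2015).
\bibitem[SS]{SS} N. Sheridan, I. Smith, {\it Homological mirror symmetry for generalized Greene--Plesser mirrors}, Invent. Math. 224 (2021).
\bibitem[Si]{Si} C. Simpson, {\it Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).
\end{thebibliography}

\end{document}
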